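\documentclass[12pt]{report}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{condition}{Condition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\R}{{\bf R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Almgren's Torus Bubble Problem and the Stability of
Spherical Voronoi Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\chapter*{Abstract}

Almgren asked whether a stable cluster of soap bubbles in $\R^3$ can
contain a bubble which is a torus. We prove that it can. For every
$g\ge1$ we construct a cluster of $6g+1$ bubbles, one of which has
genus $g$. The cluster has nonnegative second variation, and it has
least area among its $C^1$ small deformations with the same volumes.

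The main step is that every spherical Voronoi cluster in $\R^n$ which
obeys Plateau's laws is stable. This answers a question of Kusner for
such clusters. It was known for M\"obius images of flat partitions of
the sphere, which never contain a torus.

We estimate the second derivative of area with
respect to volume, and we get lower bounds by filling in the surface
with a flat model. The filling of a cluster is a polyhedral complex in
$\R^{n+1}$, and the volumes of its faces give a sharp bound for the
second variation.

\chapter{Introduction}

A cluster of soap bubbles traps several volumes of air and adjusts its
shape to reduce the area of its films. We model it by disjoint bounded
open sets $\Omega_1,\dots,\Omega_k$ in $\R^n$, the bubbles, together
with the exterior $\Omega_0$. These $k+1$ sets are the cells. Let
$\Sigma_{ij}$ be the interface between $\Omega_i$ and $\Omega_j$, let
$A$ be the total area of the interfaces, and let $V=(V_1,\dots,V_k)$ be
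the volumes of the bubbles.

The cluster is in equilibrium if it is a critical point of
\begin{equation}\label{energy}
E=A-(n-1)\,\kappa\cdot V
\end{equation}
for some constants $\kappa=(\kappa_1,\dots,\kappa_k)$, which we call
the pressures. It is stable if also $E''\ge0$ for every smooth
deformation with $V'=0$. For a deformation which fixes the volumes,
this says that $A''\ge0$.

Familiar bubbles are topological balls. The first problem in the
collection of Sullivan and Morgan \cite{SM}, due to Almgren, asks
whether some bubble of a stable cluster in $\R^3$ can be a torus. We
answer it as follows.

\vspace{.1in}\noindent
{\bf The Torus Bubble Theorem }{\it
For every $g\ge1$ there is a stable cluster of $6g+1$ bubbles in $\R^3$
in which one bubble is a handlebody of genus $g$. No sufficiently $C^1$
small deformation of this cluster encloses the same volumes with less
area.}
\vspace{.1in}

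The minimum is not strict. The clusters contain chains of bubbles which
can bend without changing the area or the volumes. We will show that
these motions and the rigid motions are the only neutral ones.

\section{Background to Almgren's Problem}

Films which minimize area in $\R^3$ obey Plateau's laws \cite{T}: they
meet in threes at $120^\circ$ along curves, and the curves meet in
fours. Equilibrium double bubbles with a torus do exist, and the proof
of the double bubble theorem excludes them by showing that they are
unstable \cite{HMRR}.

Milman and Neeman introduced the spherical Voronoi clusters which we
use below. They showed that a stable cluster with a connected film,
whose cells share a plane of symmetry, is of this type \cite{MN1}, and
they identified the minimizers for up to five bubbles in high enough
dimensions \cite{MN1,MN2}. Recent preprints prove that the standard
bubbles minimize area for all $k\le n+1$ \cite{S1,S2,S3}. None of these
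minimizers contains a torus. Clusters with torus bubbles have been
reported for soap films \cite{D} and for fluids with unequal surface
tensions \cite{IF}. To our knowledge the evidence that they are stable
is numerical.

Kusner asked whether a cluster made of pieces of spheres which obey
Plateau's laws must be stable \cite{SM}. The closest result to ours is
due to Milman and Xu \cite{MX}. For $n\ge3$ they prove stability, in
each of the three space forms, for the M\"obius images of regular flat
Voronoi partitions of the sphere. The cells of a flat partition are
convex, so this class contains no torus either. Theorem \ref{main}
removes the flatness hypothesis in $\R^n$.

\section{The Necklace of Seven Bubbles}\label{necklace}

Let $z_1,\dots,z_7$ be the vertices of a regular heptagon of side $1$
in the plane $x_3=0$, centered at the origin. Let $N_j$ be the closed
unit ball about $z_j$. Cut $\R^3$ into seven wedges along the
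$x_3$-axis according to the nearest vertex, and let the $j$th bubble be
the part of $N_j$ in the $j$th wedge.

Since $|z_j|=1/(2\sin\frac\pi7)>1$, the balls miss the axis. So only
consecutive bubbles touch. They share a flat disk, and the three films
at its rim meet at $120^\circ$. Every half-plane bounded by the axis
cuts the union of the bubbles in a round disk. Hence this union is an
unknotted solid torus, and the exterior together with $\infty$ is also
a solid torus. Rings of this kind appear in \cite{MN1}.

Now invert about a point of the seventh bubble. That bubble becomes the
exterior, and the old exterior becomes a bounded torus. We see one
large bubble, with a chain of six others passing through it from wall
to wall. Inversion preserves spheres and angles, and the new cluster is
in equilibrium. The difficulty is to prove that it is stable.

\section{The Case of a Single Bubble}\label{single}

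Our method has a parallel in Bray's thesis \cite{B}, which studies a surface
of constant mean curvature through its area $A(V)$ as a function of the
enclosed volume. Bray bounds $A''(V)$ from above by flowing the surface
and applying the trace inequality $|\Pi|^2\ge H^2/(n-1)$ to its second
fundamental form. In flat space the result is $(A^{n/(n-1)})''\le0$. To
bound from below the area of the competitors of a Schwarzschild sphere,
he replaces its interior by a cone which matches it along the boundary.
There the Euclidean isoperimetric inequality applies.

We use a filling to bound $A''(V)$ from below. For the unit sphere the
argument is classical. Given a normal velocity $f$, extend it into the
ball by a flow $\nabla u$ which expands volume uniformly, so that
$\Delta u=d$ is constant and $\partial_\nu u=f$. Reilly's formula
\cite{Re} gives
\[
E''=\int_{S^{n-1}}|\nabla f|^2-(n-1)f^2
\ \ge\ \int_{|x|<1}|\nabla^2u|^2-d^2 .
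\]
The trace inequality $|\nabla^2u|^2\ge d^2/n$ now yields
$(A^{n/(n-1)})''\ge0$, and stability when $d=0$. This is the simplest
case of Colesanti's inequality \cite{Co}, proved as in Kolesnikov and
Milman \cite{KM}.

The interfaces of a cluster lie on different spheres, and their
fillings do not fit together in $\R^n$. They do fit together one
dimension higher. Chapter \ref{stability} carries out the argument on
the resulting complex, and chapter \ref{genus} applies it to Almgren's
problem.

\chapter{The Stability Inequality}\label{stability}

Let $n\ge2$, and let ${\cal P}$ be the space of functions
\[
\varphi(x)=\beta+c\cdot x-\tfrac12\kappa|x|^2
\]
on $\R^n$. It carries the Lorentzian inner product
\begin{equation}\label{lorentz}
\ip{\varphi}{\tilde\varphi}
=c\cdot\tilde c+\kappa\tilde\beta+\tilde\kappa\beta
=\nabla\varphi\cdot\nabla\tilde\varphi
+\kappa\tilde\varphi+\tilde\kappa\varphi ,
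\end{equation}
where the last expression does not depend on $x$. For any list
$a=(a_1,\dots,a_k)$ we set $a_0=0$ and $a_{ij}=a_i-a_j$.

\begin{definition}
Let $\varphi_1,\dots,\varphi_k\in{\cal P}$ have coefficients
$(\beta_i,c_i,\kappa_i)$ with $\kappa_i>0$. If the sets
\[
\Omega_i=\{\varphi_i>\varphi_j\mbox{ for all }j\ne i\},
\qquad 0\le i\le k,
\]
are all nonempty, they form a spherical Voronoi cluster. Its interfaces
are the compact sets
$\Sigma_{ij}=\{\varphi_i=\varphi_j=\max_l\varphi_l\}$.
\end{definition}

\begin{condition}\label{plateau}
$\ip{\varphi_{ij}}{\varphi_{ij}}=1$ whenever $i\ne j$ and $\Sigma_{ij}$
is nonempty.
\end{condition}

This condition expresses Plateau's laws. By (\ref{lorentz}), it says
that at each point the gradients of the largest $\varphi_i$ are the
vertices of a regular unit simplex. In particular they are affinely
independent, so each $\Sigma_{ij}$ is a manifold with corners. Its unit
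normal from $\Omega_i$ to $\Omega_j$ is $\nu_{ij}=-\nabla\varphi_{ij}$,
and its principal curvatures equal $\kappa_{ij}$. Thus the cluster is
in equilibrium with pressures $\kappa$. On the face of
$\partial\Sigma_{ij}$ which touches a third cell $\Omega_l$, put
\[
\mu_{ij}=\frac{\nu_{il}+\nu_{jl}}{\sqrt3},\qquad
q_{ij}=\frac{\kappa_{il}+\kappa_{jl}}{\sqrt3}.
\]
The vector $\mu_{ij}$ is the outward conormal.

Consider a deformation with initial velocity $Y$, and let
$f_{ij}=Y\cdot\nu_{ij}$ on $\Sigma_{ij}$. The standard variation
formulas \cite{HMRR,MN1} state that $V'=v(f)$ and $E''=Q(f)$, where
\[
v_i(f)=\sum_{j\ne i}\int_{\Sigma_{ij}}f_{ij},\qquad 1\le i\le k,
\]
\begin{equation}\label{Q}
Q(f)=\sum_{i<j}\left(\int_{\Sigma_{ij}}
|\nabla^\Sigma f_{ij}|^2-(n-1)\kappa_{ij}^2f_{ij}^2
-\int_{\partial\Sigma_{ij}}q_{ij}f_{ij}^2\right).
\end{equation}
Sums over pairs always include the index $0$. Let ${\cal H}$ be the
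closure of the set of such $f$ in $\prod_{i<j}H^1(\Sigma_{ij})$. Both
$v$ and $Q$ are continuous on ${\cal H}$. By mollification and weak
closedness, ${\cal H}$ contains the normal components of every
Lipschitz vector field.

\begin{definition}
For $(x,t)\in\R^{n+1}$ let $\ell_i(x,t)=\beta_i+c_i\cdot x-\kappa_it$.
The filling of the cluster is the union of the walls
\[
D_{ij}=\{(x,t)\ |\ t\ge\tfrac12|x|^2,\
\ell_i=\ell_j=\max_l\ell_l\}.
\]
Define the symmetric $k\times k$ matrix $B$ by
\[
a\cdot Ba=\sum_{i<j}\frac{|D_{ij}|}{|\nabla\ell_{ij}|}\,a_{ij}^2,
\]
where $|D_{ij}|$ is the $n$-dimensional volume.
\end{definition}

On the paraboloid $t=\frac12|x|^2$ we have $\ell_i=\varphi_i$. This is
the usual lifting of a power diagram \cite{Au}. We identify the
paraboloid with $\R^n$, so that $D_{ij}$ is a flat convex set which
meets it in $\Sigma_{ij}$. The walls are compact because the $\kappa_i$
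are positive. If $\Sigma_{ij}$ is nonempty, then $|D_{ij}|>0$. The
adjacency graph of the cells is connected, so $B$ is positive definite.

\begin{theorem}\label{main}
Suppose a spherical Voronoi cluster in $\R^n$ satisfies condition
\ref{plateau}. Then for all $f\in{\cal H}$,
\[
Q(f)\ \ge\ -\frac{n-1}{n}\;v(f)\cdot B^{-1}v(f).
\]
In particular the cluster is stable.
\end{theorem}

For one bubble this is the inequality $(A^{n/(n-1)})''\ge0$ of section
\ref{single}. The constant is sharp for every cluster. Indeed, the
divergence theorem for $\partial_t$, on the part of the solid
paraboloid where $\ell_i$ is largest, gives $B\kappa=V$. Criticality
under dilation gives $A=n\kappa\cdot V$. So for a dilation both sides
equal $-n(n-1)\kappa\cdot V$.

We will also need to know the neutral variations.

\begin{theorem}\label{neutral}
Under the same hypotheses, suppose that $f\in{\cal H}$, $v(f)=0$, and
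$Q(f)=0$. Then on each component of the interior of $\Sigma_{ij}$,
$f_{ij}$ equals an affine function $\psi$ with
$\ip{\psi}{\varphi_{ij}}=0$.
\end{theorem}

\section{Thickening the Filling}

To avoid elliptic equations on a singular complex, we spread the walls
into a smooth weight. For $\eps>0$ and $y\in\R^k$ let
\[
\Lambda(y)=\eps\log\sum_{i=0}^ke^{y_i/\eps},\qquad
G(x,t)=\nabla^2\Lambda(\ell(x,t)).
\]
With $p_i=e^{\ell_i/\eps}/\sum_le^{\ell_l/\eps}$ and
$w_{ij}=p_ip_j/\eps$, we have
\[
G(a,b):=a\cdot Gb=\sum_{i<j}w_{ij}\,a_{ij}b_{ij}.
\]
Thus $G$ is positive definite. We write $|a|_G^2=G(a,a)$, and we sum
this over the components when $a$ is a vector or tensor with values in
$\R^k$.

Choose $t_0$ so large that all walls lie in $\{t<t_0\}$. Let $\zeta$ be
a smooth function of superlinear growth with $\zeta=0$ for $t\le t_0$
and $\zeta''>0$ for $t>t_0$. Put
\[
\rho=\tfrac12|x|^2-t+\zeta(t),\qquad K=\{\rho\le0\}.
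\]
Then $K$ is a smooth compact convex body, and it agrees with the solid
paraboloid below the level $t_0$.

\begin{lemma}\label{limits}
If $h$ is continuous with compact support, then as $\eps\to0$,
\[
\int_Kw_{ij}h\to\frac1{|\nabla\ell_{ij}|}\int_{D_{ij}}h,\qquad
\int_{\R^n}w_{ij}h\,dx\to\int_{\Sigma_{ij}}h .
\]
In particular $B_\eps:=\int_KG$ tends to $B$.
\end{lemma}
{\em Proof.}
No three of the $\ell_i$ agree on a hyperplane. Otherwise one would be
a convex combination of the other two, and its cell would be empty.

Use $\ell_{ij}=\eps s$ as one coordinate and hold $n$ others fixed.
Then $p_ip_j\le e^{-|s|}$. Over points of $\{\ell_{ij}=0\}$ where
$\ell_i$ exceeds all $\ell_l$ with $l\ne i,j$, the product $p_ip_j$
tends to $e^s/(1+e^s)^2$, whose integral is $1$. Over points where some
$\ell_l$ is larger, it tends to $0$. Dominated convergence gives the
first limit.

On $\R^n$ the weight $w_{ij}$ is exponentially small on compact sets
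disjoint from $\Sigma_{ij}$. Near $\Sigma_{ij}$ the same argument
applies, using $|\nabla\varphi_{ij}|=1$ on $\Sigma_{ij}$. \qed

\section{The Flow on the Filling}

Fix $F\in C_c^\infty(\R^n,\R^k)$, and increase $t_0$ so that the
support of $F$ lies below that level. Extend $F$ by zero to the rest of
$\partial K$. Greek indices run over the $n+1$ coordinates $(x,t)$, and
repeated ones are summed. Let
\[
d=B_\eps^{-1}\int_{\R^n}GF\,dx\ \in\R^k ,
\]
and let $u:K\to\R^k$ solve
\begin{equation}\label{neumann}
\partial_\alpha(G\,\partial_\alpha u)=Gd\ \mbox{ in }K,\qquad
\rho_\alpha\,\partial_\alpha u=F\ \mbox{ on }\partial K .
\end{equation}
The area element of the paraboloid is $|\nabla\rho|\,dx$, so our choice
of $d$ is the compatibility condition. The Lax--Milgram theorem gives a
solution. It is smooth on $K$, because after multiplication by $G^{-1}$
the principal part is the Neumann Laplacian on each component. Write
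$Z_\alpha=\partial_\alpha u$ and $Z'=(Z_1,\dots,Z_n)$.

The vector field
\[
J_\beta=G(Z_\alpha,\partial_\alpha Z_\beta)-G(Z_\beta,d)
\]
satisfies
\begin{equation}\label{bochner}
\dv J\ \ge\ |\nabla^2u|_G^2-|d|_G^2 .
\end{equation}
We prove this in the appendix. It holds because $G$ is log-concave in
the sense of Nakano, a notion for matrix weights developed by Raufi
\cite{Ra} and Cordero-Erausquin \cite{CE}. Define
\[
Q_\eps(F)=\int_{\R^n}|\nabla F|_G^2+(\partial_tG)(F,F)\,dx .
\]

\begin{lemma}\label{reilly}
We have
\[
\int_K|\nabla^2u|_G^2+\int_{|x|^2<2t_0}|Z'-\nabla F|_G^2\,dx
\ \le\ Q_\eps(F)+d\cdot B_\eps d .
\]
\end{lemma}
{\em Proof.}
We compute the flux of $J$ through $\partial K$. With
$W=\rho_\beta Z_\beta$, which equals $F$ on $\partial K$,
\begin{equation}\label{flux}
J\cdot\nabla\rho=G(Z_\alpha,\partial_\alpha W)
-\rho_{\alpha\beta}G(Z_\alpha,Z_\beta)-G(W,d).
\end{equation}
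On the part of $\partial K$ with $t\ge t_0$ we have $W=0$. There
$\partial_\alpha W$ is proportional to $\rho_\alpha$, so the first and
third terms vanish. The second is nonpositive by convexity.

Below $t_0$ use the coordinates $(x,\rho)$, which preserve volume. In
them $Z$ has components $(Z',W)$ and $\partial_\rho=-\partial_t$. Let
$D_1,\dots,D_n$ be the derivatives in $x$ at fixed $\rho$. Summing over
$a\le n$,
\[
G(Z_\alpha,\partial_\alpha W)=G(Z_a,D_aW)+G(W,\partial_\rho W),
\]
\[
Gd=D_a(GZ_a)+G\,\partial_\rho W-(\partial_tG)W .
\]
Hence on the paraboloid
\[
J\cdot\nabla\rho=G(Z_a,D_aF)-|Z'|_G^2-F\cdot D_a(GZ_a)
+(\partial_tG)(F,F).
\]
Integrate with respect to $dx$, integrate the third term by parts, and
complete the square. The flux through the paraboloid is
$Q_\eps(F)-\int|Z'-\nabla F|_G^2\,dx$. The lemma now follows from
(\ref{bochner}). \qed

Let $f_{ij}$ be the restriction of $F_{ij}$ to $\Sigma_{ij}$. By lemma
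\ref{limits}, $d$ tends to $\bar d=B^{-1}v(f)$ as $\eps\to0$. The next
lemma is the trace inequality. Its constant is $1/n$, rather than
$1/(n+1)$, because the walls have dimension $n$.

\begin{lemma}\label{trace}
$\displaystyle\liminf_{\eps\to0}\int_K|\nabla^2u|_G^2
\ \ge\ \frac1n\,\bar d\cdot B\bar d$.
\end{lemma}
{\em Proof.}
First we bound $\int_K|Z|_G^2$. The function $\sigma=e^\rho-1$
satisfies $-1\le\sigma\le0$ and $\nabla^2\sigma\ge c>0$ on $K$. On
$\partial K$ it vanishes and has the same gradient as $\rho$. Multiply
(\ref{bochner}) by $-\sigma$ and integrate, to get
$\int_KJ\cdot\nabla\sigma\ge-d\cdot B_\eps d$. Formula (\ref{flux})
holds with $\sigma$ in place of $\rho$. Integrating its first term by
parts gives
\[
c\int_K|Z|_G^2\le\int_{\R^n}|F|_G^2\,dx
-2\int_KG(\sigma_\beta Z_\beta,d)+d\cdot B_\eps d .
\]
By the Cauchy--Schwarz inequality and lemma \ref{limits},
$\int_K|Z|_G^2$ stays bounded.

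Now fix a wall $D_{ij}$ of positive volume. Let $\nabla^D$ and
$\Delta^D$ be the gradient and Laplacian in the directions parallel to
it. Let $0\le\chi\le1$ be a smooth cutoff, compactly supported in the
interior of $K$ and in the open set where $\ell_i$ and $\ell_j$ exceed
all other $\ell_l$. We take $\chi$ to be constant in the normal
direction near the wall.

On the support of $\chi$, every $p_l$ with $l\ne i,j$ is exponentially
small. So is $w_{ij}$ where $\nabla\chi\ne\nabla^D\chi$. Since
$\nabla\log p_i=\eps^{-1}\sum_lp_l\nabla\ell_{il}$ and
$\nabla^D\ell_{ij}=0$, so is $\nabla^D\log w_{ij}$. Test
(\ref{neumann}) against $\chi a$, where $a$ is constant and $a_{ij}=1$.
The bound on $\int|Z|_G^2$ disposes of the exponentially small terms,
and we obtain
\[
\int w_{ij}\chi\,\Delta^Du_{ij}
=-\int w_{ij}\nabla^Du_{ij}\cdot\nabla^D\chi+o(1)
=d_{ij}\int w_{ij}\chi+o(1).
\]
Pointwise,
$n|\nabla^2u_{ij}|^2\ge(\Delta^Du_{ij})^2
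\ge2d_{ij}\Delta^Du_{ij}-d_{ij}^2$. Therefore
\[
\liminf_{\eps\to0}\int_Kw_{ij}|\nabla^2u_{ij}|^2
\ge\frac{\bar d_{ij}^{\,2}}{n|\nabla\ell_{ij}|}\int_{D_{ij}}\chi .
\]
Let $\chi$ increase to $1$ on the interior of the wall, and sum over
the walls. \qed

\section{Recovering the Second Variation}

\begin{lemma}\label{recover}
With $f_{ij}$ the restriction of $F_{ij}$ to $\Sigma_{ij}$,
\[
\lim_{\eps\to0}Q_\eps(F)=Q(f)+R(F),\qquad
R(F)=\sum_{i<j}\int_{\Sigma_{ij}}
(\partial_{\nu_{ij}}F_{ij}-\kappa_{ij}f_{ij})^2 .
\]
\end{lemma}
{\em Proof.}
At each point the gradients of the largest $\varphi_i$ are affinely
independent. By a partition of unity there is therefore a smooth vector
field $\xi$ on $\R^n$ such that, for every pair $i,j$,
\begin{equation}\label{xi}
\xi\cdot\nabla\varphi_{ij}=-\kappa_{ij}
\quad\mbox{in a neighborhood of }\Sigma_{ij}.
\end{equation}
On the paraboloid $G=\nabla^2\Lambda(\varphi)$. The difference between
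its derivative along $\xi$ and $\partial_tG$ is the derivative of
$\nabla^2\Lambda$ in the direction $a=\xi\cdot\nabla\varphi+\kappa$.
The derivative of $p_i$ in that direction is
$\eps^{-1}\sum_jp_ip_ja_{ij}$. By (\ref{xi}) this is exponentially
small on compact sets. So we may replace $\partial_tG$ by the
derivative along $\xi$ and integrate by parts. Lemma \ref{limits} gives
\begin{equation}\label{qlim}
\lim_{\eps\to0}Q_\eps(F)=\sum_{i<j}\int_{\Sigma_{ij}}
|\nabla F_{ij}|^2-\dv(F_{ij}^2\,\xi).
\end{equation}

Fix an interface and drop the subscripts. By (\ref{xi}) we have
$\xi\cdot\nu=\kappa$ on $\Sigma$ and $\xi\cdot\mu=q$ on
$\partial\Sigma$. Differentiating (\ref{xi}) along $\nu$ gives
$\nu\cdot\partial_\nu\xi=-\kappa^2$. Split the divergence into its
tangential and normal parts. The divergence theorem on $\Sigma$ yields
\[
\int_\Sigma\dv(F^2\xi)=\int_\Sigma(n-1)\kappa^2f^2
+\int_{\partial\Sigma}qf^2
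+\int_\Sigma\left(2\kappa f\,\partial_\nu F-\kappa^2f^2\right).
\]
Substituting this in (\ref{qlim}) proves the lemma. \qed

\section{Proof of Theorems \ref{main} and \ref{neutral}}

Let $f$ come from a smooth compactly supported vector field $Y$. Then
$F_i=-Y\cdot\nabla\varphi_i$ satisfies $F_{ij}=f_{ij}$ on
$\Sigma_{ij}$. We can make $R(F)$ as small as we please without
changing $f$. To do so, let $i\ge1$, and let $\chi$ be smooth with
compact support in the open set where $\varphi_i$ and $\varphi_j$
exceed all other $\varphi_l$. Adding $\chi\varphi_{ij}$ to $F_i$
subtracts $\chi$ from $\partial_\nu F_{ij}$ on $\Sigma_{ij}$. It does
not change $f$, and it does not affect the other interfaces. The
restrictions of such $\chi$ are dense in $L^2(\Sigma_{ij})$.

Lemmas \ref{reilly}, \ref{trace} and \ref{recover} give
\[
Q(f)+R(F)\ \ge\ -\left(1-\tfrac1n\right)v(f)\cdot B^{-1}v(f).
\]
Let $R(F)\to0$ and extend to ${\cal H}$ by continuity. This proves
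theorem \ref{main}.

For theorem \ref{neutral}, take an interior point of $\Sigma_{ij}$ and
a small ball $U$ in $\R^{n+1}$ about it. The hyperplane
$\{\ell_{ij}=0\}$ crosses the paraboloid transversally there. So for
small $|s|$ the convex sets $K_s=K\cap U\cap\{\ell_{ij}=s\}$ are
uniformly Lipschitz. Let $\omega_s=K_s\cap\partial K$. The Poincar\'e
and trace inequalities on $K_s$, applied to $Z'_{ij}$, give
\[
\min_{b\in\R^n}\int_{\omega_s}|\nabla F_{ij}-b|^2
\le C\int_{K_s}|\nabla^2u_{ij}|^2
+C\int_{\omega_s}|Z'_{ij}-\nabla F_{ij}|^2 .
\]
Here and below $C$ depends only on the cluster and on $U$. In
$U\cap\{|\ell_{ij}|<\eps\}$ we have $w_{ij}\ge1/(C\eps)$. Average over
$|s|<\eps$, apply lemma \ref{reilly}, and let first $\eps\to0$ and then
$R(F)\to0$. The result is
\[
\min_{b\in\R^n}\int_{\omega_0}
|\nabla^\Sigma f_{ij}+\kappa_{ij}f_{ij}\nu_{ij}-b|^2
\le C\left(Q(f)+v(f)\cdot B^{-1}v(f)\right).
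\]
This also extends to ${\cal H}$ by continuity.

If the right side vanishes, then
$\nabla^\Sigma f_{ij}+\kappa_{ij}f_{ij}\nu_{ij}$ is a locally constant
vector $b$. Hence on each component $f_{ij}$ agrees with an affine
function $\psi$ of gradient $b$. By (\ref{lorentz}),
$\ip{\psi}{\varphi_{ij}}=-b\cdot\nu_{ij}+\kappa_{ij}f_{ij}=0$. \qed

\chapter{Bubbles of Any Genus}\label{genus}

From now on $n=3$. Let $\Sigma$ be the union of the interfaces of a
cluster. The following is the precise form of the torus bubble theorem.

\begin{theorem}\label{torus}
For each $g\ge1$ there are a stable cluster of $6g+1$ bubbles in
$\R^3$, one of them a handlebody of genus $g$, and a number $\delta>0$
with the following property. Let $\Phi:\Sigma\to\R^3$ be continuous,
and suppose that on each interface it is $C^1$ and within $\delta$ of
the identity in the $C^1$ norm. If $\Phi(\Sigma)$ encloses the same
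volumes as $\Sigma$, then
\[
\mbox{Area}(\Phi(\Sigma))\ge\mbox{Area}(\Sigma).
\]
Equality holds only if $\Phi(\Sigma)$ is again the film of a spherical
Voronoi cluster with the same pressures.
\end{theorem}

\section{Construction of the Clusters}

A M\"obius transformation $\Psi$ with conformal factor $\lambda$ acts
on ${\cal P}$ by $\varphi\mapsto(\lambda\varphi)\circ\Psi^{-1}$, and
this action preserves (\ref{lorentz}). This is clear for similarities.
The inversion $x/|x|^2$ sends $(\beta,c,\kappa)$ to
$(-\kappa/2,c,-2\beta)$. Since $\lambda>0$, the action respects which
of several functions is largest. It sends $|x-z|^2$ to a constant when
$\Psi(z)=\infty$.

The necklace of section \ref{necklace} is the spherical Voronoi cluster
of the functions $\frac12(1-|x-z_j|^2)$, and it satisfies condition
\ref{plateau}. Invert about any point $z$ of the seventh bubble, and
subtract the seventh function from all eight. The other seven then have
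positive pressures, because the seventh function was the largest at
$z$. So theorem \ref{main} applies, and the inverted necklace is
stable. This already answers Almgren's question.

For higher genus we shrink the chain and repeat it. Take a point of
$\partial N_7$ outside the other six balls, and choose $z$ inside
$N_7$, close to that point and off the plane $x_3=0$. Invert about $z$,
and follow with a similarity so that $N_7$ goes to the outside of the
unit sphere. As $z$ approaches the chosen point, the radius of the
inverted sphere $\partial N_7$ tends to infinity while the inverted
balls $N_1,\dots,N_6$ stay bounded. So after the similarity these six
balls lie in an arbitrarily small neighborhood of a point of the unit
sphere. Take $g$ rotated copies of this chain, in disjoint small balls
centered on the unit sphere.

Let $\theta_i=(r_i^2-|x-o_i|^2)/2r_i$, for $1\le i\le6g$, be the
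functions of these balls, where $o_i$ is the center and $r_i$ the
radius. Let
\[
\theta_0=\tfrac12(|x|^2-1),\qquad \theta_T=0,\qquad T=6g+1,
\]
and define our cluster by $\varphi_i=\theta_i-\theta_0$. Its pressures
are $1+1/r_i$ and $1$. The function $\theta_i$ of a small ball can be
largest only on that ball, so different chains do not interact.
Condition \ref{plateau} therefore holds, and the cluster is stable by
theorem \ref{main}. One chain turns the unit ball into a solid torus.
Hence $\Omega_T$ is a boundary connected sum of $g$ solid tori, which
is a handlebody of genus $g$.

Each chain, together with the exterior, forms a cycle of seven cells.
We call consecutive cells in such a cycle neighbors. The cell
$\Omega_T$ touches every other cell, and the remaining interfaces lie
between neighbors. Every interface has connected interior. The singular
set consists of disjoint circles, one for each pair of neighbors, where
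that pair meets $\Omega_T$.

\section{Area as a Function of the Volumes}

Keeping $\theta_T=0$, condition \ref{plateau} reads
\begin{equation}\label{constraints}
\ip{\theta_i}{\theta_i}=1\ \mbox{ for }i\ne T,\qquad
\ip{\theta_i}{\theta_j}=\tfrac12\ \mbox{ for neighbors}.
\end{equation}
By transversality and compactness, nearby solutions define clusters of
the same type, which vary smoothly with the solution. The pressures do
not change if each $\theta_i$ changes by an affine function $\psi_i$.

\begin{lemma}\label{family}
The nearby solutions of (\ref{constraints}) with the given pressures
form a smooth manifold ${\cal M}$. Its tangent space consists of the
affine $\psi_i$ which solve the linearized equations. All clusters in
${\cal M}$ have the same area and the same volumes.
\end{lemma}
{\em Proof.}
We show that the linearization is onto, even when restricted to affine
$\psi_i$. The affine functions form the orthogonal complement of the
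constant function $1$ in ${\cal P}$. So we can prescribe the inner
products of $\psi_i$ with any elements of ${\cal P}$ which are linearly
independent modulo constants.

Solve for $\psi_0$ first, and then for $\psi_1,\dots,\psi_6$ along each
chain. Until the last step we need only that two neighbors are
independent modulo constants. This holds because they span a positive
definite plane, while $1$ is a null vector. The last step needs the
independence of $1,\theta_5,\theta_6,\theta_0$. In the original
necklace these correspond to $|x-z|^2$ and the functions of
$N_5,N_6,N_7$. The latter three are independent, since their centers
are not collinear. They are even in $x_3$, and $|x-z|^2$ is not.

Thus the nearby solutions have coordinates $(\kappa,s)$, where $s$ is a
coordinate on the fibers. Each is an equilibrium, so
$dA=2\kappa\cdot dV$. This is the cluster form of the relation
$A'(V)=H$ in \cite{B}. For $E=A-2\kappa\cdot V$ it gives
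$dE=-2V\cdot d\kappa$. Hence $E$ does not depend on $s$. Neither does
$V=-\frac12\partial E/\partial\kappa$, and so neither does $A$. \qed

A tangent vector $(\psi_i)$ to ${\cal M}$, with $\psi_T=0$, moves
$\Sigma_{ij}$ with normal velocity $\psi_i-\psi_j$. This velocity
determines the vector. Indeed, if $\psi_i$ vanishes on $\Sigma_{iT}$,
then it is a multiple of $\theta_i$, and it is also orthogonal to
$\theta_i$. Let ${\cal N}\subset{\cal H}$ be the space of these
velocities.

\begin{lemma}\label{kernel}
If $f\in{\cal H}$, $v(f)=0$, and $Q(f)=0$, then $f\in{\cal N}$.
\end{lemma}
{\em Proof.}
By theorem \ref{neutral}, each $f_{ij}$ is an affine function
$\psi^{ij}=-\psi^{ji}$ orthogonal to $\varphi_{ij}$. Its normal
derivative is $\kappa_{ij}f_{ij}$, so
$\Delta^\Sigma f_{ij}+2\kappa_{ij}^2f_{ij}=0$.

By theorem \ref{main}, $f$ is $Q$-orthogonal to every $h$ with
$v(h)=0$. On a circle where cells $i,j,l$ meet, $h$ can take any smooth
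values with $h_{ij}+h_{jl}+h_{li}=0$, since $v(h)$ can be corrected in
the interiors of the interfaces. Integrating (\ref{Q}) by parts, we
find that $\partial_\mu f-qf$ is the same for the three ordered pairs
$ij$, $jl$, $li$. By (\ref{lorentz}),
\[
\partial_{\mu_{ij}}f_{ij}-q_{ij}f_{ij}
=-\tfrac1{\sqrt3}\ip{\psi^{ij}}{\varphi_{il}+\varphi_{jl}}
=-\tfrac2{\sqrt3}\ip{\psi^{ij}}{\varphi_{jl}} .
\]
So $\ip{\psi^{ij}}{\varphi_{jl}}$, $\ip{\psi^{jl}}{\varphi_{li}}$ and
$\ip{\psi^{li}}{\varphi_{ij}}$ have a common value $\gamma$.

Let $S=\psi^{ij}+\psi^{jl}+\psi^{li}$. Then
$\ip{S}{\varphi_{ij}}=0-\gamma+\gamma=0$, and likewise
$\ip{S}{\varphi_{jl}}=0$. The affine function $S$ vanishes on the
circle. By (\ref{lorentz}), so do its derivatives normal to the circle.
Hence $S=0$.

Every circle touches $\Omega_T$. So $\psi_i=\psi^{iT}$ satisfies
$\psi^{ij}=\psi_i-\psi_j$ for every interface. The relations
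$\ip{\psi^{ij}}{\varphi_{ij}}=0$ are the linearization of
(\ref{constraints}). \qed

Let ${\cal N}^\perp$ be the complement of ${\cal N}$ in ${\cal H}$ for
the $L^2$ inner product. There are constants $c,C>0$ such that
\begin{equation}\label{coercive}
Q(h)+C|v(h)|^2\ge c\|h\|_{H^1}^2\qquad\mbox{for }h\in{\cal N}^\perp .
\end{equation}
Otherwise there are $h_m\in{\cal N}^\perp$ of norm one with
$v(h_m)\to0$ and $\limsup Q(h_m)\le0$. All terms of $Q$ except the
gradient term are weakly continuous. So a weak limit $h$ has $v(h)=0$
and $Q(h)\le0$. By theorem \ref{main} and lemma \ref{kernel} it lies in
${\cal N}\cap{\cal N}^\perp=\{0\}$. But then $Q(h_m)\to1$ along the
subsequence, a contradiction.

\section{Proof of the Torus Bubble Theorem}

It remains to pass from (\ref{coercive}) to the area itself. Let
${\cal X}$ be the space of collections $f=(f_{ij})$ of $C^1$ functions
on the interfaces, with $f_{ji}=-f_{ij}$ and with
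$f_{ij}+f_{jl}+f_{li}=0$ on each singular circle $\Gamma$. Identify
collars of $\Gamma$ in its three interfaces with one another, using
distance from $\Gamma$. Extend $\mu_{ij}$ over its collar as a unit
tangent field. With a fixed cutoff $\chi$ which equals $1$ near
$\Gamma$, define on $\Sigma_{ij}$
\[
Y_f=f_{ij}\,\nu_{ij}+\chi\,\frac{f_{il}+f_{jl}}{\sqrt3}\,\mu_{ij}.
\]
The second term is absent outside the collars. On $\Gamma$ the three
expressions agree, for each is the vector normal to $\Gamma$ whose
products with the three normals are given by $f$. So $Y_f$ is Lipschitz
on $\Sigma$, and ${\cal X}\subset{\cal H}$.

Every $\Phi(\Sigma)$ as in the theorem equals
$(\mathrm{id}+Y_f)(\Sigma)$ for some $f\in{\cal X}$ which is small with
$\delta$. To see this, extend $\Phi|_{\Sigma_{ij}}$ to a diffeomorphism
$\Phi_{ij}$ of $\R^3$ which is $C^1$ close to the identity, and solve
\[
\varphi_{ij}\bigl(\Phi_{ij}^{-1}(x+Y_f(x))\bigr)=0,
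\qquad x\in\Sigma_{ij}.
\]
At each point this is one equation for one unknown, or three equations
for three unknowns in a collar. The derivative in the unknowns is close
to minus the identity. So there is a unique small solution, and it is
small in $C^1$. At $x\in\Gamma$ the normal plane to $\Gamma$ meets
$\Phi(\Gamma)$ at a unique nearby point $x+Y$. The numbers
$Y\cdot\nu_{ij}$ solve the three equations, so by uniqueness
$f\in{\cal X}$. The map $\mathrm{id}+Y_f$ carries $\partial\Sigma_{ij}$
onto $\Phi(\partial\Sigma_{ij})$, and therefore carries $\Sigma_{ij}$
onto $\Phi(\Sigma_{ij})$.

Let $E(f)$ and $V(f)$ be the energy (\ref{energy}) and the volumes of
$(\mathrm{id}+Y_f)(\Sigma)$, with $\kappa$ fixed. They are integrals of
smooth functions of $x$, $f$ and $\nabla^\Sigma f$. Hence their first
and second derivatives are bounded forms in the $H^1$ norm, and these
forms depend continuously on $f$ in the $C^1$ norm. At $f=0$ we have
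$V'=v$ and $E''=Q$. Here the variation formulas extend from smooth
fields to $Y_f$ by continuity in $H^1$.

The clusters in ${\cal M}$ correspond to a smooth family
$f_s\in{\cal X}$, with $f_0=0$ and tangent space ${\cal N}$. They are
equilibria, so by lemma \ref{family},
\[
E'(f_s)=0,\qquad E(f_s)=E(0),\qquad V(f_s)=V(0).
\]
Apply the inverse function theorem to the $L^2$ projection of $f_s$ on
${\cal N}$. It shows that a small $f$ can be written as $f_s+h$, with
$s$ small and with $h\in{\cal N}^\perp$ small in $C^1$.

Suppose now that $V(f)=V(0)$. Expanding about $f_s$, we find as
$\delta\to0$ that
\[
|v(h)|=o(1)\|h\|_{H^1},\qquad
E(f)-E(0)=\tfrac12Q(h)+o(1)\|h\|_{H^1}^2 .
\]
By (\ref{coercive}), for $\delta$ small enough,
\[
\mbox{Area}(\Phi(\Sigma))-\mbox{Area}(\Sigma)=E(f)-E(0)
\ \ge\ \frac c4\,\|h\|_{H^1}^2 .
\]
If the areas are equal, then $h=0$ and the deformed cluster belongs to
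${\cal M}$. This proves theorem \ref{torus}. \qed

\section{Conjectures}

The neutral motions of our clusters come from the flexibility of the
chains. Theorem \ref{neutral} suggests that a suitably braced chain
would have none.

\begin{conjecture}
There is a stable cluster in $\R^3$ with a torus bubble whose only
neutral variations are rigid motions.
\end{conjecture}

We have not decided Kusner's question for clusters of spherical pieces
which are not Voronoi clusters. The construction of the filling uses
the fact that each $\varphi_i$ is the largest of all the functions on
its own cell.

The filling also makes sense on the sphere and in hyperbolic space,
where the solid paraboloid is replaced by a ball or a solid
hyperboloid. Both are convex. We have not carried out the calculations
there, but we expect the same result.

\begin{conjecture}
Every bounded spherical Voronoi cluster in the sphere or in hyperbolic
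space which obeys Plateau's laws is stable.
\end{conjecture}

\appendix
\chapter{Calculations with the Matrix Weight}

Here we prove (\ref{bochner}). The first step is the Bochner formula
for a matrix weight; compare \cite{CE}. Equation (\ref{neumann}) says
that
\[
d=\partial_\beta Z_\beta+G^{-1}(\partial_\beta G)Z_\beta .
\]
Apply $G\,\partial_\alpha$ to both sides. Since $d$ is constant,
\[
\partial_\beta(G\,\partial_\alpha Z_\beta)
=-G\,\partial_\alpha(G^{-1}\partial_\beta G)\,Z_\beta .
\]
As $\partial_\alpha Z_\beta$ is symmetric in $\alpha$ and $\beta$, it
follows that
\[
\dv J=|\nabla^2u|_G^2-|d|_G^2+N,
\]
where, with $X=(\partial_\alpha G)Z_\alpha$,
\[
N=X\cdot G^{-1}X-(\partial_\alpha\partial_\beta G)(Z_\alpha,Z_\beta).
\]

We must show that $N\ge0$. This is a real form of the classical Nakano
semipositivity of the Fubini--Study metric, and it can be checked
directly. Fix a point, and let $I$ be a random index which equals $i$
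with probability $p_i$. For $a\in\R^k$ put $\hat a=a_I-{\bf E}\,a_I$.
The derivatives of $\Lambda$ are cumulants:
\begin{align*}
\eps\,\nabla^2\Lambda(a,b)&={\bf E}\,\hat a\hat b,\\
\eps^2\,\nabla^3\Lambda(a,b,c)&={\bf E}\,\hat a\hat b\hat c,\\
\eps^3\,\nabla^4\Lambda(a,b,c,e)&={\bf E}\,\hat a\hat b\hat c\hat e
-{\bf E}\,\hat a\hat b\;{\bf E}\,\hat c\hat e
-{\bf E}\,\hat a\hat c\;{\bf E}\,\hat b\hat e
-{\bf E}\,\hat a\hat e\;{\bf E}\,\hat b\hat c .
\end{align*}
The vectors $L_\alpha=\partial_\alpha\ell\in\R^k$ are constant. Let
$\eta=\hat L_\alpha\hat Z_\alpha$. Every function of $I$ with mean zero
has the form $\hat a$, so
\[
X\cdot G^{-1}X
=\max_a\left(2\eps^{-2}\,{\bf E}\,\eta\hat a
-\eps^{-1}\,{\bf E}\,\hat a^2\right)
=\eps^{-3}\operatorname{Var}\eta .
\]
The first two terms of
$\eps^3\nabla^4\Lambda(L_\alpha,Z_\alpha,L_\beta,Z_\beta)$ also add up
to $\operatorname{Var}\eta$. They cancel in $N$, and what is left is
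\begin{align*}
\eps^3N&={\bf E}\,\hat L_\alpha\hat L_\beta\;
{\bf E}\,\hat Z_\alpha\hat Z_\beta
+{\bf E}\,\hat L_\alpha\hat Z_\beta\;
{\bf E}\,\hat Z_\alpha\hat L_\beta\\
&=\tfrac12\,{\bf E}\left(\hat L_\alpha(I)\hat Z_\alpha(I')
+\hat Z_\alpha(I)\hat L_\alpha(I')\right)^2\ \ge\ 0,
\end{align*}
where $I'$ is an independent copy of $I$. This proves (\ref{bochner}).

\end{document}
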